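\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fB}{\mathfrak B}

\title{Horn Recursions and Degree Bounds in Quantum Schubert Calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Horn-type criterion for the nonvanishing of the Levi-movable Gromov--Witten invariants of an arbitrary flag variety $G/P$. Such an invariant is nonzero exactly when it satisfies a list of inequalities indexed by the nonzero invariants of a Levi subgroup. For cominuscule varieties this is a closed recursion, and it decides the vanishing of every structure constant of the small quantum cohomology ring. The same argument gives sharp degree bounds in positive genus, for all cominuscule varieties and for isotropic subbundles of symplectic and orthogonal bundles.
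\end{abstract}

\maketitle

\section{Introduction and Main Results}

Let $X=G/P$ be a complex flag variety. Its small quantum cohomology ring has a basis of Schubert classes $\sigma_w$ over $\mathbb Z[q]$, indexed by the minimal coset representatives $w\in W^P$. For $m\geq3$, the coefficient of $q^d$ times the point class in $\sigma_{w_1}*\cdots*\sigma_{w_m}$ is the Gromov--Witten invariant $\langle\sigma_{w_1},\ldots,\sigma_{w_m}\rangle_d$. It counts the maps $\mathbb P^1\to X$ of degree $d$ that send $m$ given points into general translates of the corresponding Schubert varieties \cite{FP}.

We ask which of these numbers are nonzero. Fulton and Woodward \cite{FW} found the smallest powers of $q$ in a product of two classes. Yong \cite{Yong} recovered their result for Grassmannians from a nonvanishing criterion for rectangles, related to the Horn inequalities, and asked for all the powers that appear. These were found by Postnikov \cite{Post} for Grassmannians, and by Buch, Chaput, Mihalcea and Perrin \cite{BCMP} for cominuscule varieties.

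For individual invariants, the model is Horn's recursion. A Schubert problem on a Grassmannian has a solution exactly when it satisfies inequalities indexed by the solvable problems on smaller Grassmannians. Belkale gave a geometric proof of this \cite{Be06} and extended it to the quantum cohomology of Grassmannians \cite{Be08}. Purbhoo and Sottile \cite{PS} extended it to the classical cohomology of cominuscule varieties.

For a general $G/P$, Belkale and Kumar singled out the \emph{Levi-movable} invariants. These index the inequalities of the additive \cite{BK06} and multiplicative \cite{BK16} eigenvalue problems for compact groups. They also found necessary conditions of Horn type \cite{BK06}. In classical cohomology, sufficient conditions were later obtained in types $A$, $B$ and $C$ \cite{Ri,BK10,Re}. We give a criterion that is necessary and sufficient in every type and every degree.

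To state it we need some notation. Allow $G$ to be any connected reductive group. Fix $T\subset B\subset P$, the opposite Borel subgroup $B^-$, and the Levi decomposition $P=LU$. Let $R$ be the set of roots of $U$. The \emph{depth} of $\alpha\in R$ is the sum of its coefficients on the simple roots outside $L$. Write $R_j$ for the set of roots of depth $j$.

Fix a smooth projective curve $C$ of genus $g$ with distinct points $p_1,\ldots,p_m$. A \emph{flagged bundle} is a principal $G$-bundle $E$ on $C$ together with points $b_i\in E_{p_i}/B^-$. A \emph{$P$-reduction} is a section $s$ of $E/P$. Its \emph{type} is $\tau=(\delta;w_1,\ldots,w_m)$, where:
\begin{itemize}
\item $\delta\in X_*(T)/\mathbb Z\Phi_L^\vee$ is the degree of $s$, normalized so that a character $-\lambda$ of $P$ gives a line bundle of degree $\langle\lambda,\delta\rangle$;
\item $w_i\in W^P$ records that $s(p_i)$ lies in the cell $B^-w_iP/P$ relative to $b_i$.
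\end{itemize}
The degree $\delta$ determines the topological type of $E$. We say that $\tau$ \emph{occurs} if the general flagged bundle of this topological type has a reduction of type $\tau$. For a $W_L$-stable subset $D\subseteq R$, put
\begin{equation}\label{chi}
\chi_\tau(D)=\Big\langle\sum_{\alpha\in D}\alpha,\delta\Big\rangle+(1-g)|D|-\sum_{i=1}^m\#\{\alpha\in D: w_i\alpha<0\}.
\end{equation}
Then $\chi_\tau(R)$ is the expected dimension of the space of reductions of type $\tau$.

Suppose that $g=0$ and $m\ge3$. If $\chi_\tau(R)=0$, let $\langle\tau\rangle$ be the number of reductions of type $\tau$ on a general flagged bundle. Otherwise let $\langle\tau\rangle=0$. When $\delta$ comes from the coroot lattice, the general bundle is trivial and $\langle\tau\rangle=\langle\sigma_{w_1},\ldots,\sigma_{w_m}\rangle_\delta$. For other $\delta$, the number $\langle\tau\rangle$ is again an ordinary invariant of $G/P$, after a Seidel shift at $p_1$; see \cite{Be04,CMP}. The shift serves only to interpret our results and is not used in the proofs.

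Call $\tau$ \emph{balanced} if $\chi_\tau(R_j)=0$ for every $j$. The nonzero balanced invariants are the Levi-movable ones (compare Lemma~\ref{block}).

Let $x\in W$ be of minimal length in its double coset $W_LxW_L$, and set
\[
Q_x=L\cap xPx^{-1},\qquad D_x=R\cap xR .
\]
Then $Q_x$ is a standard parabolic subgroup of $L$, and its Weyl group preserves $D_x$. Consider a type $\tau'=(\delta';u_1,\ldots,u_m)$ for the pair $(L,Q_x)$ that lies \emph{over} $\delta$, meaning that $\delta'$ maps to $\delta$. Put $\tau\tau'=(\delta';w_1u_1,\ldots,w_mu_m)$, and define $\chi_{\tau\tau'}(D_x)$ by formula \eqref{chi}.

\begin{theorem}\label{main}
Let $g=0$ and $m\geq3$, and let $\tau$ be a balanced type for any $G/P$. The following are equivalent:
\begin{itemize}
\item[(I)] $\langle\tau\rangle\neq0$;
\item[(II)] $\chi_{\tau\tau'}(D_x)\geq0$ for every $x$ and every type $\tau'$ for $L/Q_x$ over $\delta$ with $\langle\tau'\rangle\neq0$.
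\end{itemize}
The implication {\rm(II)}$\Rightarrow${\rm(I)} holds for every $\tau$ with $\chi_\tau(R)=0$, balanced or not.
\end{theorem}

For cominuscule varieties no hypothesis is needed, and the criterion can be iterated.

\begin{theorem}\label{comin}
Let $X$ be a product of cominuscule varieties. Then every type with $\chi_\tau(R)=0$ is balanced, and every $L/Q_x$ is again a product of cominuscule varieties. Hence Theorem~\ref{main} decides the vanishing of every invariant $\langle\sigma_{w_1},\ldots,\sigma_{w_m}\rangle_d$ of $X$, by induction on the semisimple rank.
\end{theorem}

For example, let $X=LG(n,2n)$, so that $L/Q_x=Gr(r,n)$ and $D_x=\{e_a+e_b:a\le b\le r\}$ for some $r$. Condition (II) asks that
\[
\sum_{i=1}^m\#\{a\leq b\text{ in }I_i: w_i(e_a+e_b)<0\}\ \leq\ (r+1)e+\binom{r+1}{2}
\]
whenever the general flagged vector bundle of rank $n$ and degree $-d$ on $\mathbb P^1$ has a finite, nonzero number of subbundles of rank $r$ and degree $-e$ in the Schubert positions $I_1,\ldots,I_m\subseteq\{1,\ldots,n\}$.

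In positive genus we find that the dimension count is the only obstruction.

\begin{theorem}\label{genus}
Let $g\geq1$, and assume one of the following:
\begin{itemize}
\item[(a)] $G$ is simple, $G/P$ is cominuscule, and $m$ is arbitrary;
\item[(b)] $m=0$, and $P$ is the stabilizer of an isotropic $k$-plane in $G=Sp_{2k+v}$, or in $G=SO_{2k+v}$ with $v\geq3$.
\end{itemize}
Then the flagged bundles with a reduction of type $\tau$ form a family of codimension $\max(0,-\chi_\tau(R))$.
\end{theorem}

Put $\epsilon=1$ in the symplectic case and $\epsilon=-1$ in the orthogonal case. Part (b) says in particular that a general bundle has an isotropic subbundle of rank $k$ and degree $-d$ if and only if
\[
d\,(v+k+\epsilon)\ \geq\ (g-1)\Big(kv+\frac{k(k+\epsilon)}2\Big).
\]
The corresponding statement for vector bundles is a theorem of Hirschowitz \cite{Hi}; see also \cite{RT}. Maximal isotropic subbundles were treated by Choe and Hitching \cite{CH12,CH14}. Holla and Narasimhan \cite{HN} gave a general upper bound for the minimal degree, valid for all $G/P$.

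We now explain the method. The proofs in \cite{Be06,Be08,PS}, like Schofield's formula for generic $\mathrm{Ext}$ groups of quiver representations \cite{Sch}, analyze a general tangent or conormal vector. They rely on a group having finitely many orbits on such vectors, which fails for general $P$. We use a second solution of the problem instead, because pairs of points of $G/P$ always fall into finitely many orbits. Sottile and White \cite{SW} used pairs of solutions to study Galois groups of Schubert problems.

For a flagged bundle, let $\cG$ be the sheaf of sections of $\ad E$ whose value at each $p_i$ lies in the Borel subalgebra of $b_i$. A reduction $s$ defines a $P$-bundle $E_P$, a subbundle $\cP_s=\cG\cap\ad E_P$, and a quotient bundle $N_s=\cG/\cP_s$. Let $h(\tau)$ be the dimension of $H^1(N_s)$ for a general pair $(E,s)$ of type $\tau$. By Lemma~\ref{generic} below, $\tau$ occurs exactly when $h(\tau)=0$.

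\begin{theorem}\label{key}
Let $G/P$, $g$, $m$ and $\tau$ be arbitrary. For a general pair $(E,s)$ of type $\tau$ there is a reduction $s'$ of the same type, possibly equal to $s$, with the following property. The vector bundle
\[
\cD=\big(\cG/(\cP_s+\cP_{s'})\big)/\mathrm{torsion}
\]
has $H^0(\cD)=0$, and the map $H^1(N_s)\to H^1(\cD)$ is an isomorphism. In particular, $\chi(\cD)=-h(\tau)$.
\end{theorem}

We prove this in Section~2. To apply it, we pass to the Levi subgroup. The reduction $s$ induces a flagged $L$-bundle $E_L=E_P/U$, whose flag at $p_i$ is the image in $L$ of the intersection of $P$ with the Borel subgroup of $b_i$. The depth filtration of $\fg/\fp$ is $P$-stable, so it gives a filtration of $N_s$ by subbundles, with associated graded bundle $\gr N_s$. The root spaces $\fg_{-\alpha}$ with $\alpha\in R\setminus D_x$ span a $Q_x$-submodule of $\gr(\fg/\fp)$. A $Q_x$-reduction $r$ of $E_L$ therefore defines a subbundle $\cA_r\subseteq\gr N_s$. Put $\cD_r=\gr N_s/\cA_r$.

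Below, \emph{very general} means outside a countable union of proper closed substacks. By Lemma~\ref{generic}(c), $E_L$ is very general when $(E,s)$ is.

\begin{corollary}\label{levi}
For a very general pair $(E,s)$ of type $\tau$, there are an $x$ and a $Q_x$-reduction $r$ of $E_L$ with $\chi(\cD_r)\leq-h(\tau)$.
\end{corollary}

\begin{proof}
Take $s'$ and $\cD$ from Theorem~\ref{key}, and let $\cA$ be the kernel of $N_s\to\cD$. Over a dense open subset of $C$, the pair $(s,s')$ has a constant relative position $x$. There it defines a reduction to $P\cap xPx^{-1}$, whose image in $L$ is $Q_x$. The resulting section of $E_L/Q_x$ extends to a section $r$ over all of $C$.

Give $\cA$ the filtration induced from $N_s$, so that $\gr\cA$ is a subsheaf of $\gr N_s$. At the generic point of $C$, the sheaf $\cA$ corresponds to $(\fp+x\fp x^{-1})/\fp$. This space is spanned by the $\fg_{-\alpha}$ with $\alpha\in R\setminus D_x$. Thus $\gr\cA$ and $\cA_r$ agree generically. Since $\cA_r$ is saturated, it contains $\gr\cA$ with torsion quotient. Hence $\chi(\cA)\leq\chi(\cA_r)$, and so $\chi(\cD_r)\leq\chi(\cD)=-h(\tau)$.
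\end{proof}

\noindent\emph{Proof of Theorems~\ref{main} and \ref{comin}.}
Let $(E,s)$ be very general of type $\tau$.

Suppose that $\chi_\tau(R)=0$ and $\langle\tau\rangle=0$. Then $h(\tau)>0$, so Corollary~\ref{levi} gives a reduction $r$ with $\chi(\cD_r)<0$. By Lemma~\ref{special}, we may choose $r$ so that its type $\tau'$ has expected dimension zero. Then $\langle\tau'\rangle\ne0$ by Lemma~\ref{generic}(b), and $\chi_{\tau\tau'}(D_x)<0$ by Lemma~\ref{euler}. Thus (II) implies (I).

Conversely, let $\tau$ be balanced with $\langle\tau\rangle\neq0$. Then $H^1(N_s)=0$, so $H^1(\gr N_s)=0$ by Lemma~\ref{block}. If $\langle\tau'\rangle\neq0$, then $E_L$ has a reduction $r$ of type $\tau'$. Since $\cD_r$ is a quotient of $\gr N_s$, we have $H^1(\cD_r)=0$. Therefore $\chi_{\tau\tau'}(D_x)=\chi(\cD_r)\geq0$.

Finally, $X$ is a product of cominuscule varieties exactly when $P$ is defined by a coweight $\varpi$ whose values on roots lie in $\{-1,0,1\}$. In that case $R=R_1$. Moreover $Q_x$ is defined in $L$ by $x\varpi$, which has the same property. \qed

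\section{Four Lemmas and the Proof of Theorem~\ref{key}}

Let $\fB$ be the stack of flagged bundles of the topological type determined by $\delta$. Let $\fB_\tau$ be the stack of pairs $(E,s)$ of type $\tau$. An object of $\fB_\tau$ is a $P$-bundle of degree $\delta$ with, at each $p_i$, a point of the associated orbit $Pw_i^{-1}B^-/B^-$. The stacks of $G$-bundles and of $P$-bundles of a fixed topological type are smooth and connected. (See \cite{Ho} for reductive groups; a $P$-bundle degenerates to its Levi bundle.) Hence $\fB$ and $\fB_\tau$ are smooth and irreducible. First-order deformations of their objects are classified by $H^1(\cG)$ and $H^1(\cP_s)$, respectively.

Choose a smooth morphism $S\to\fB$ from a smooth variety such that $Y=\fB_\tau\times_\fB S$ is nonempty. Then $Y$ is a smooth scheme of finite type, whose fibers over $S$ are the spaces of reductions of type $\tau$. Write $\pi:Y\to S$ for the projection. The map from a tangent space of $S$ to $H^1(\cG)$ is onto, and a tangent vector lifts to $Y$ exactly when its class comes from $H^1(\cP_s)$. Thus
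\begin{equation}\label{dpi}
\ker d\pi=H^0(N_s),\qquad \operatorname{coker}d\pi=H^1(\cG)/\operatorname{im}H^1(\cP_s)=H^1(N_s).
\end{equation}

\begin{lemma}\label{generic}
{\rm(a)} The image of $\fB_\tau\to\fB$ has codimension $h(\tau)$.

{\rm(b)} On a very general flagged bundle, every parabolic reduction $s$ has $H^1(N_s)=0$. Its type occurs, and the reductions of that type form a smooth scheme of dimension $\chi(N_s)$.

{\rm(c)} Every flagged $L$-bundle of degree $\delta$ is induced by some pair of type $\tau$.
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from \eqref{dpi} and generic smoothness, since there are only countably many types. For (c), extend the structure group from $L$ to $G$. Transport the flag at $p_i$ by the map $L/B_L^-\to G/B^-$, $\ell\mapsto\ell w_i^{-1}$, where $B_L^-=L\cap B^-$. This map is well defined because $w_i\in W^P$.
\end{proof}

\begin{lemma}\label{euler}
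We have $\chi(N_s)=\chi_\tau(R)$ and $\chi(\gr_jN_s)=\chi_\tau(R_j)$. If $r$ is a $Q_x$-reduction of $E_L$ of type $\tau'$, then $\chi(\cD_r)=\chi_{\tau\tau'}(D_x)$.
\end{lemma}

\begin{proof}
The sheaf $N_s$ consists of the sections of $E_P\times^P(\fg/\fp)$ whose value at each $p_i$ lies in the image of the Borel subalgebra of $b_i$. The reduction $r$ refines $s$ to a reduction to the parabolic subgroup $Q_xU$, with position $y_i=w_iu_i$ at $p_i$. In a suitable frame of this reduction at $p_i$, the Borel subgroup of $b_i$ is $y_i^{-1}B^-y_i$. The image of its Lie algebra is then spanned by the $\fg_{-\alpha}$ with $\alpha\in R$ and $y_i\alpha>0$.

In this frame all the subspaces involved are spanned by root spaces. So $\cD_r$ is obtained from the bundle associated with $\bigoplus_{\alpha\in D_x}\fg_{-\alpha}$ by imposing, at each $p_i$, one linear condition for every $\alpha\in D_x$ with $y_i\alpha<0$. Riemann--Roch now gives \eqref{chi}. The other two formulas are proved in the same way.
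\end{proof}

The next lemma is a form of the basic observation of Belkale and Kumar \cite{BK06,BK16}.

\begin{lemma}\label{block}
If $\tau$ is balanced and $H^1(N_s)=0$, then $H^1(\gr N_s)=0$.
\end{lemma}

\begin{proof}
Choose an effective divisor $\Delta$ with $H^1(\gr_jN_s(\Delta))=0$ for all $j$. The restriction map
\[
H^0(N_s(\Delta))\longrightarrow H^0(N_s(\Delta)|_\Delta)
\]
has kernel $H^0(N_s)$ and cokernel $H^1(N_s)$. It preserves the depth filtrations, and its graded pieces are the corresponding maps for the bundles $\gr_jN_s$. Each of these is a square matrix, since $\chi(\gr_jN_s)=0$. The whole map is therefore square, block triangular and surjective. So every diagonal block is invertible.
\end{proof}

\begin{lemma}\label{special}
Let $m\geq1$ and let $E_L$ be very general. If $\chi(\cD_r)<0$ for some $Q_x$-reduction $r$, then this holds for one whose type has expected dimension zero.
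\end{lemma}

\begin{proof}
Let $e(r)$ be the degree of the quotient of $\ad E_L$ by the subbundle of parabolic subalgebras defined by $r$. These degrees are bounded below. Among the reductions with $\chi(\cD_r)<0$, keep those with $e(r)$ minimal, and among them choose $r$ with $\sum\ell(u_i)$ maximal. By Lemma~\ref{generic}(b), it is enough to show that there are only finitely many reductions of the same type as $r$.

If not, there is a nonconstant family of them over a dense open subset of a smooth projective curve $\Gamma$. The rational map $\Gamma\times C\dashrightarrow E_L/Q_x$ is defined away from finitely many points. For each $y\in\Gamma$, its restriction to $\{y\}\times C$ extends to a reduction $r_y$.

The subbundle $\cA_{r_y}$ is the saturation of the flat limit of the nearby subbundles $\cA_{r_{y'}}$ of $\gr N_s$. Hence $\chi(\cD_{r_y})\leq\chi(\cD_r)<0$. The same argument in $\ad E_L$ gives $e(r_y)\leq e(r)$, and minimality forces equality. So the flat limit in $\ad E_L$ is already a subbundle. Since $L/Q_x$ embeds in a Grassmannian of $\operatorname{Lie}L$, our rational map is a morphism on all of $\Gamma\times C$.

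Each $r_y(p_i)$ lies in the closure of the cell indexed by $u_i$. By maximality it lies in the cell itself. Cells are affine, so $\Gamma\times\{p_1\}$ is contracted to a point. The rigidity lemma \cite[\S4]{Mu} now shows that the family is constant, a contradiction.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{key}.}
Replace $Y$ by a nonempty irreducible open subset on which $\pi$ is a smooth surjection onto a smooth locally closed subvariety $V\subseteq S$. Then
\[
Z=Y\times_SY=Y\times_VY
\]
is smooth, and so are its two projections to $Y$. Let $Z_0$ be a component of $Z$. The group $G$ has finitely many orbits on $G/P\times G/P$. So there is a dense open subset $O\subseteq Z_0\times C$ on which the relative position of $s(t)$ and $s'(t)$ is constant.

Let $z=(E,s,s')$ be any point in the image of $O$ in $Z_0$. The maps $Z_0\to Y\to\fB_\tau$ are smooth, so the pairs $(E,s)$ obtained in this way fill a dense open substack of $\fB_\tau$. We show that $s'$ has the required property. Write $\cP=\cP_s$ and $\cP'=\cP_{s'}$.

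At both $s$ and $s'$, the image of $d\pi$ is the tangent space of $V$. Hence $H^1(\cP)$ and $H^1(\cP')$ have the same image in $H^1(\cG)$. Since $H^1$ is right exact on a curve,
\[
H^1\big(\cG/(\cP+\cP')\big)=H^1(\cG)\big/\big(\operatorname{im}H^1(\cP)+\operatorname{im}H^1(\cP')\big)=H^1(N_s).
\]
Dividing by torsion does not change $H^1$. So $H^1(N_s)\to H^1(\cD)$ is an isomorphism.

Now let $\sigma\in H^0(\cD)$. A torsion sheaf has no $H^1$, so $\sigma$ lifts to a global section of $\cG/(\cP+\cP')$. Cover $C$ by two affine open sets $C_1$ and $C_2$, and lift this section to $\eta_a\in\cG(C_a)$ for $a=1,2$. On the affine set $C_1\cap C_2$ we can write
\[
\eta_1-\eta_2=\xi-\xi',\qquad \xi\in\cP(C_1\cap C_2),\quad \xi'\in\cP'(C_1\cap C_2).
\]

We use these data to deform $z$ over $\mathbb C[\varepsilon]/(\varepsilon^2)$. Glue the trivial deformations of the flagged bundle over $C_2$ and $C_1$ by $1+\varepsilon\xi$. Since $\xi$ lies in $\cP$, the constant deformations of $s$ glue. Over $C_a$, deform $s'$ to $(1+\varepsilon\eta_a)s'$. These two deformations glue because $\xi+\eta_2-\eta_1=\xi'$ lies in $\cP'$. They stay in the prescribed cells at the marked points because $\eta_a$ is a section of $\cG$. As $S\to\fB$ is smooth, the resulting deformation comes from a tangent vector to $Z$ at $z$.

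Let $t\in C_a$ be an unmarked point with $(z,t)\in O$. The smooth variety $O$ maps into a single relative position. Therefore the first-order motion of $(s(t),s'(t))$, which is $(0,\eta_a(t))$, is tangent to the $G$-orbit of this pair. This means that some element of the fiber $\cP|_t$ is congruent to $\eta_a(t)$ modulo $\cP'|_t$. In other words, $\sigma(t)=0$. Such points $t$ are dense in $C$, and $\cD$ is locally free. Hence $\sigma=0$. \qed

\section{Bounds in Positive Genus, Open Problems and Conjectures}

We always have $h(\tau)\geq\max(0,-\chi_\tau(R))$. By Lemma~\ref{generic}(a), Theorem~\ref{genus} asserts that equality holds. Take $(E,s)$ very general, with $s'$, $\cD$, $\cA$ and $r$ as in the proof of Corollary~\ref{levi}. Put $\gamma=g-1\geq0$.

\medskip
\noindent\emph{Proof of Theorem~\ref{genus}(a).}
If $\cD=0$, then $h(\tau)=0$. If $\cA=0$, then $h(\tau)=-\chi(N_s)$. Assume that neither holds.

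Here $N_s=\gr N_s$ and $\cA=\cA_r$. Theorem~\ref{key} and the sequence $0\to\cA\to N_s\to\cD\to0$ give $H^1(\cA)=0$. Let $N_r$ be the bundle attached to the reduction $r$ of $E_L$, as $N_s$ is attached to $s$. Then $H^1(N_r)=0$ by Lemma~\ref{generic}(b). The action of $\operatorname{Lie}L$ on $\fg/\fp$ induces a map
\begin{equation}\label{bracket}
N_r\otimes\cA\longrightarrow\cD .
\end{equation}

This map is generically onto. To see this, grade $\fg/\fp$ by $x\varpi$. The degrees are $1$, $0$ and $-1$, and $\cA$ corresponds to the degrees $\geq0$. The $L$-module $\fg/\fp$ is irreducible, so this nonzero $Q_x$-submodule generates it under the part of $\operatorname{Lie}L$ of degree $-1$. In particular, the part of degree $-1$ is obtained from the part of degree $0$ in one step.

If a bundle has $H^1=0$, then all its quotient bundles have slope at least $\gamma$. In characteristic zero, the least slope of a quotient bundle is additive under tensor products. So the image of \eqref{bracket} has slope at least $2\gamma\geq\gamma$. Hence $\chi(\cD)\geq0$, and $h(\tau)=0$. \qed

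\medskip
\noindent\emph{Proof of Theorem~\ref{genus}(b).}
The reduction $s$ is an isotropic subbundle $F$ of rank $k$ and degree $-d$. The Levi bundle is the pair $(F,F^\perp/F)$. Set
\[
\nu=v+\epsilon>0,\qquad y_j=\frac12+\frac{v}{2(\nu+j)},\qquad t=\frac dk-\gamma y_k .
\]
Then $\chi(N_s)=k(\nu+k)\,t$.

The parabolic subgroup $xPx^{-1}$ is defined by a coweight of the form
\[
(1^a,0^b,(-1)^{k-a-b};\,1^b,0,\ldots,0),\qquad 2b\leq v .
\]
In type $D$ the last coordinate may have the opposite sign, which affects nothing below. Put $p=a+b$. The reduction $r$ consists of subbundles $K\subseteq K'\subseteq F$ of ranks $a$ and $p$, and an isotropic subbundle $J\subseteq F^\perp/F$ of rank $b$.

Listing the roots that are positive on both coweights, we find that $\cD_r^*$ has a filtration with quotients
\[
S^2K\text{ or }\textstyle\bigwedge^2K,\qquad K\otimes(K'/K),\qquad K\otimes J^\perp,\qquad (K'/K)\otimes J.
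\]
Here $J^\perp$ is taken in $F^\perp/F$; it has rank $v-b$ and the same degree as $J$. Therefore
\begin{align*}
\operatorname{rank}\cD_r&=\tfrac12a(a+\epsilon)+av+b^2=(\nu+a)\,a\,y_a+b^2,\\
\deg\cD_r&=-(\nu-b)\deg K-p\deg K'-p\deg J .
\end{align*}
Our assumption on $v$ gives $\nu-b>0$.

We now apply Lemma~\ref{generic}(b) to $E_L$. A subbundle $M\subseteq F$ of rank $j\geq1$ satisfies $\chi(\mathcal Hom(M,F/M))\geq0$. Thus
\[
-\deg M\geq j\Big(\frac dk+\gamma\,\frac{k-j}{k}\Big)\geq j\,(t+\gamma y_j).
\]
The second inequality holds because $\nu+j\geq v$, so that
\[
y_j-y_k=\frac{v(k-j)}{2(\nu+j)(\nu+k)}\leq\frac{k-j}{k}.
\]
The same lemma, applied to $J$, gives
\[
-(\nu-b)\deg J\geq\tfrac12\gamma\, b\,\big((\nu-b)+(v-2b)\big),
\]
and hence $-\deg J\geq\gamma b/2$.

Put $c=a(\nu-b)+p^2$. Substituting these bounds, we obtain
\[
\deg\cD_r\geq ct+\gamma\Big((\nu+a)\,a\,y_a+p\,(p\,y_p-a\,y_a)+\tfrac12pb\Big).
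\]
The function $j/(\nu+j)$ is increasing, so $p\,y_p-a\,y_a\geq b/2$. The expression in large parentheses is therefore at least $(\nu+a)a\,y_a+pb\geq\operatorname{rank}\cD_r$. Hence $\chi(\cD_r)\geq ct$. Since $0\leq c\leq k(\nu+k)$, Corollary~\ref{levi} gives
\[
-h(\tau)\geq\chi(\cD_r)\geq\min\big(0,\chi(N_s)\big),
\]
as required. \qed

\medskip
Theorem~\ref{main} does not solve the whole nonvanishing problem, for two reasons.

First, condition (II) is not necessary for unbalanced types. On the flag variety of $SL_3$ we have $\sigma_{s_1}^2\sigma_{s_2}=[\mathrm{pt}]$. Yet $\{\alpha_1\}$ is one of the sets $D_x$, and $\chi_\tau(\{\alpha_1\})=-1$ for this triple. Theorem~\ref{key} does hold for all types. It would be interesting to turn it into a list of inequalities that takes the unipotent radical into account.

Second, outside the cominuscule case the types $\tau'$ in (II) need not be balanced. The theorem then reduces a Levi-movable problem for $G$ to arbitrary problems for $L$. We do not know whether the balanced $\tau'$ suffice.

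Finally, we expect Theorem~\ref{genus}(b) to extend to all flag varieties. A $P$-reduction gives a $P'$-reduction for every parabolic subgroup $P'\supseteq P$. By Lemma~\ref{generic}(b), the inequalities below are therefore necessary.

\begin{conjecture}
Let $g\geq1$ and $m=0$. A type $\tau$ occurs if and only if $\chi_\tau(R')\geq0$ for every parabolic subgroup $P'\supseteq P$, where $R'$ is the set of roots of the unipotent radical of $P'$.
\end{conjecture}

\end{document}
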